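\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\C}{{\mathbb C}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cC}{{\mathcal C}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\nrd}{nrd}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Bir}{Bir}
\DeclareMathOperator{\dv}{div}

\title{Stably rational varieties with no rational powers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct stably rational complex varieties $X$ such that no power $X^m$ and no symmetric power $\Sym^m X$ is rational, or even ruled. They are finite quotients of algebraic tori. We show that a direct product of such varieties has no rationally connected fibrations other than its projections. It follows that the birational types of stably rational varieties contain a free commutative monoid of infinite rank.
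\end{abstract}

\maketitle

\section{Statement of the main results}

A variety $X$ is \emph{stably rational} if $X\times\PP^e$ is rational for some $e$. In that case $X^m\times\PP^e$ is rational for all $m$, with the same $e$, since the projective space absorbs the copies of $X$ one at a time. It is natural to ask whether the projective space is needed at all when $m$ is large: \emph{does every stably rational variety have a rational power, or a rational symmetric power?}

The analogous question for modules has a positive answer: over a commutative ring, the direct sum of sufficiently many copies of a finitely generated stably free module is free \cite{Lam}. For varieties, Gong and Xu \cite{GX} recently found a stably rational irrational $X$ for which $\Sym^2X$ and all $X^m$ with $m\geqslant 2$ are rational. To our knowledge, the general question has remained open.

We show that the answer is negative. All varieties are defined over $\C$. A variety is \emph{ruled} if it is birational to a product $Z\times\PP^1$.

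\begin{theorem}\label{th1}
For every $d=2^k$ with $k\geqslant 48$ there is a non-singular projective variety $X_d$ of dimension $d$ such that for all $m\geqslant 1$:
\begin{itemize}
\item[{\rm (i)}] the variety $X_d^m\times\PP^d$ is rational;
\item[{\rm (ii)}] for every subgroup $\Pi\subset S_m$, the quotient $X_d^m/\Pi$ is not ruled.
\end{itemize}
In particular, $X_d$ is stably rational, and all its powers and symmetric powers are irrational.
\end{theorem}

The varieties $X_d$ are birational to finite quotients of tori. Let $M$ be a lattice, $N$ its dual, and $G\subset GL(M)$ a finite group. The group $G$ acts on the torus $T_M=\operatorname{Spec}\C[M]$. We write $x^u$ for the character given by $u\in M$.

\begin{definition}\label{defwide}
The pair $(M,G)$ is a \emph{wide lattice} if the following conditions hold.
\begin{itemize}
\item[(W1)] We have $\rk M\geqslant 4$ and $-1\in G$, and $G$ acts freely on $M\setminus\{0\}$.
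\item[(W2)] For all non-zero $u\in M$ and $v\in N$ there is $g\in G$ with $\langle gu,v\rangle\geqslant 5$.
\end{itemize}
A variety birational to $T_M/G$ is then called a \emph{wide quotient}.
\end{definition}

\begin{definition}
A dominant rational map $Y\dashrightarrow Z$ is a \emph{rationally connected fibration} if, on non-singular projective models where it is a morphism, its general fibre is irreducible and rationally connected. The fibre or the base may be a point.
\end{definition}

Theorem~\ref{th1} rests on the following description of these fibrations.

\begin{theorem}\label{th2}
Let $(M_i,G_i)$, $1\leqslant i\leqslant m$, be wide lattices, and put $Y_i=T_{M_i}/G_i$. Let $\Pi\subset S_m$ be a subgroup such that $(M_i,G_i)$ depends only on the $\Pi$-orbit of $i$, and put
$$
Y=(Y_1\times\dots\times Y_m)/\Pi .
$$
Then for every rationally connected fibration $Y\dashrightarrow Z$ there is a $\Pi$-invariant subset $J\subset\{1,\dots,m\}$ such that
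$$
\C(Z)=\C\Bigl(\prod_{i\in J}Y_i\Bigr)^{\Pi}
$$
as subfields of $\C(Y)$.
\end{theorem}

Take $\Pi$ trivial. The factors are unirational, so all projections are rationally connected fibrations. By the theorem, the fields $\C(Y_i)$ are exactly the minimal subfields different from $\C$ that come from such fibrations. They also generate $\C(Y)$. This gives the next claim.

\begin{corollary}\label{cor1}
Every birational map between two direct products of wide quotients is, after a permutation of the factors, a product of birational maps between the factors.
\end{corollary}

The varieties $X_d$ will be wide quotients, and their dimensions are distinct. Hence we obtain a free monoid.

\begin{corollary}\label{cor2}
The finite products $\prod_d X_d^{m_d}$ are stably rational, not ruled, and pairwise non-birational.
\end{corollary}

\section{Stably rational wide quotients}\label{sec2}

To apply Theorem~\ref{th2} we need wide quotients that are stably rational. They come from stably free modules over quaternion orders.

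Let $d=4r$ be a power of $2$ with $r\geqslant 2^{46}$, and let $\zeta\in\C$ be a primitive root of unity of order $4r$. In Hamilton's quaternions $\C\oplus\C j$ consider the group $G$ generated by $\zeta$ and $j$, and the ring
$$
\Lambda=\Z[\zeta]\oplus\Z[\zeta]j .
$$
The elements $\zeta^l$ and $\zeta^lj$, $0\leqslant l<2r$, form a $\Z$-basis of $\Lambda$. Denote them by $g_1,\dots,g_d$. Then $G=\{\pm g_1,\dots,\pm g_d\}$. Let $B=\Q\Lambda$; this is a division algebra.

\begin{proposition}\label{proplattice}
There is a left $\Lambda$-submodule $M\subset B$ such that $M\oplus\Lambda\cong\Lambda\oplus\Lambda$ and $(M,G)$ is a wide lattice of rank $d$.
\end{proposition}

We prove this in Section~\ref{sec5}.

\begin{proof}[Proof of Theorem~\ref{th1}]
Take $M$ as in Proposition~\ref{proplattice}, and let $X_d$ be a non-singular projective model of $T_M/G$. We write $\approx$ for birational equivalence. We use the no-name lemma \cite[Section~3]{CS}: if $G$ acts faithfully on a variety $Y$ and linearly on a vector space $L$, then $(Y\times L)/G\approx (Y/G)\times L$.

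The group $G$ permutes the basis $g_1,\dots,g_d$ up to sign. It therefore permutes, up to sign, the functions
$$
\frac{x^{g_l}-1}{x^{g_l}+1},\qquad l=1,\dots,d,
$$
which generate $\C(T_\Lambda)$. So $T_\Lambda$ is equivariantly birational to the representation $L=\Lambda\otimes\C$. This representation has a faithful two-dimensional summand $L_0$. Since $T_M\times T_\Lambda\cong T_\Lambda\times T_\Lambda$ equivariantly, we get
$$
X_d\times\PP^d\approx (T_M\times L)/G\approx (L\times L)/G\approx (L_0/G)\times\PP^{2d-2}.
$$
The surface $L_0/G$ is unirational, hence rational. Thus $X_d\times\PP^d$ is rational, and (i) follows by induction on $m$.

By Theorem~\ref{th2}, the general fibre of any rationally connected fibration of $X_d^m/\Pi$ has dimension divisible by $d$. A ruling would have fibres of dimension one. This proves (ii).
\end{proof}

\section{Proof of Theorem~\ref{th2}}\label{sec3}

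By a \emph{valuation} of a function field over $\C$ we mean either the trivial valuation or $w=b\ord_E$, where $b$ is a positive integer and $E$ is a prime divisor on a normal model. The restriction of such a valuation to a subfield containing $\C$ is of the same kind. This follows from Abhyankar's inequality and \cite[Lemma~2.45]{KM}.

Let $T$ be a torus with coordinates $x_1,\dots,x_n$, and let
$$
\omega_T=\frac{dx_1}{x_1}\wedge\dots\wedge\frac{dx_n}{x_n}.
$$
For a valuation $w=b\ord_E$ of $\C(T)$ put
$$
A_T(w)=b\,(1+\ord_E\omega_T).
$$
For the trivial valuation put $A_T(w)=0$.

Suppose that $w$ is non-trivial and vanishes on all characters. Then $w$ has a centre on the non-singular variety $T$, and $A_T(w)$ is its usual log discrepancy. In that case $A_T(w)\geqslant 1$, with equality only if $w=\ord_E$ for a prime divisor $E\subset T$.

We need two estimates, both proved in Section~\ref{sec4}.

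\begin{proposition}\label{propnewton}
Let $T=T_M$, and let $S$ be a torus, possibly a point. Let
$$
f=\sum_{u\in M}f_ux^u\neq 0,\qquad f_u\in\C(S),
$$
be a finite sum, and let $P$ be the convex hull of $\{u\mid f_u\neq 0\}$. Suppose that $\lambda>0$ satisfies $\lambda(P-P)\cap M=\{0\}$. Then for every valuation $w$ of $\C(T\times S)$, with restriction $w'$ to $\C(S)$,
$$
\lambda\Bigl(w(f)-\min_u w(f_ux^u)\Bigr)\leqslant A_{T\times S}(w)-A_S(w').
$$
In particular, taking $f=1$, we have $A_{T\times S}(w)\geqslant A_S(w')$.
\end{proposition}

\begin{proposition}\label{propinertia}
Let $T=T_M$, and let $\Gamma\subset GL(M)$ be a finite group such that $\rk(\gamma-1)\geqslant 4$ for all $\gamma\neq 1$ in $\Gamma$. Let $w=\ord_E$ be a valuation of $\C(T)$ with ramification index $e$ over $\C(T)^\Gamma$. If $e>1$, then $A_T(w)\geqslant 2e$.
\end{proposition}

In the setting of Theorem~\ref{th2}, let $N_i$ be the dual of $M_i$, and put
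$$
T_i=T_{M_i},\qquad T=T_1\times\dots\times T_m,\qquad
\Gamma=(G_1\times\dots\times G_m)\rtimes\Pi .
$$
Then $Y=T/\Gamma$. Let $\gamma\neq1$ be an element of $\Gamma$. Either $\gamma$ moves some summand $M_i$ to another one, or it acts on some $M_i$ by a non-trivial element of $G_i$. In both cases $\gamma-1$ is injective on $M_i$. So Proposition~\ref{propinertia} applies to $\Gamma$.

Fix a rationally connected fibration $\pi\colon Y\dashrightarrow Z$. We argue by induction on $m$. If $\pi$ is birational or $Z$ is a point, there is nothing to prove. Assume that both the base and the fibres have positive dimension. It is enough to establish the following:
\begin{equation}\label{claim}
\C(Z)\subset\C\Bigl(\prod_{l\neq i}T_l\Bigr)\quad\text{for some } i.
\end{equation}
Indeed, the functions in $\C(Z)$ are $\Pi$-invariant, so they are then independent of all factors in the $\Pi$-orbit of $i$. Let $J'$ be the complement of this orbit. The map $\pi$ factors through $Y'=(\prod_{l\in J'}Y_l)/\Pi$. The general fibre of $Y'\dashrightarrow Z$ is dominated by the general fibre of $\pi$, so it is irreducible and rationally connected. The induction hypothesis now applies to $Y'$.

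We prove \eqref{claim} in four steps.

\medskip
{\bf Step 1. The linear system.}
Let $z_1,\dots,z_\nu$ be non-zero generators of the field $\C(Z)$. Write $z_l=p_l/p_0$, where $p_0,\dots,p_\nu$ have no common factor in the factorial ring $\C[T]$. The $z_l$ are $\Gamma$-invariant, so each $\gamma\in\Gamma$ multiplies all the $p_l$ by the same unit. Hence the Laurent polynomials
$$
f^{(l)}=\prod_{\gamma\in\Gamma}\gamma p_l
$$
are $\Gamma$-invariant, have no common factor, and satisfy $f^{(l)}/f^{(0)}=z_l^{|\Gamma|}$. Put $W_0=\{f^{(0)},\dots,f^{(\nu)}\}$.

Let $Q_i\subset M_i\otimes{\mathbb R}$ be the convex hull of the $M_i$-components of all exponents occurring in $W_0$. It is $G_i$-invariant, and in particular symmetric about the origin. If $Q_i=\{0\}$, then \eqref{claim} holds, because $\C(\prod_{l\neq i}T_l)$ is algebraically closed in $\C(T)$. So we assume that $Q_i\neq\{0\}$ for all $i$ and derive a contradiction.

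Put
$$
\tau_i=\min_{v\in N_i\setminus\{0\}}\ \max_{u\in Q_i}\ \langle u,v\rangle .
$$
By (W2), this is a positive integer. Put $c_i=1/\tau_i$. We claim that
\begin{equation}\label{packing}
2c_i(Q_i-Q_i)\cap M_i=\{0\}.
\end{equation}
Let $v$ attain the minimum defining $\tau_i$. A lattice point $u$ of $2c_i(Q_i-Q_i)=4c_iQ_i$ satisfies $\langle gu,v\rangle\leqslant 4$ for all $g\in G_i$. So $u=0$ by (W2).

\medskip
{\bf Step 2. The systems of coefficients.}
Renumber the factors so that
$$
c_1\geqslant c_2\geqslant\dots\geqslant c_m .
$$
For $0\leqslant i\leqslant m$ put $S_i=T_{i+1}\times\dots\times T_m$. Define finite sets $W_i\subset\C[S_i]$ inductively. Expand each $f\in W_{i-1}$ as
$$
f=\sum_{u\in M_i}f_ux^u,\qquad f_u\in\C[S_i],
$$
and let $W_i$ be the set of all non-zero coefficients $f_u$ obtained in this way. These sets have the following properties.
\begin{itemize}
\item The elements of $W_i$ have no common factor, since such a factor would divide all elements of $W_0$. The set $W_m$ consists of non-zero constants.
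\item The exponents $u\in M_i$ occurring in $W_{i-1}$ have convex hull $Q_i$.
\item Each $f\in W_{i-1}$ is $G_i$-invariant. In particular, $f_{-u}=f_u$.
\end{itemize}
For a valuation $w$ of $\C(T)$ write $w(W_i)=\min_{f\in W_i}w(f)$, and set
$$
\psi_i(w)=c_i\bigl(w(W_{i-1})-w(W_i)\bigr),\qquad
\Psi(w)=\sum_{i=1}^m\psi_i(w).
$$

\medskip
{\bf Step 3. The main inequality.}
Let $w=\ord_E$ be a valuation of $\C(T)$, and let $e$ be its ramification index over $\C(Y)$. We show that
\begin{equation}\label{main}
\Psi(w)\leqslant A_T(w)-e.
\end{equation}

Let $w_i$ be the restriction of $w$ to $\C(S_i)$, and put $A_i=A_{S_i}(w_i)$. By Proposition~\ref{propnewton}, these integers satisfy
$$
A_T(w)=A_0\geqslant A_1\geqslant\dots\geqslant A_m=0.
$$
Define $v_i\in N_i$ by $\langle u,v_i\rangle=w(x^u)$ for $u\in M_i$. In view of \eqref{packing}, we can apply Proposition~\ref{propnewton} to $T_i\times S_i$ with $\lambda=2c_i$. For every $f\in W_{i-1}$ and every $u$ with $f_u\neq0$ it gives
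\begin{equation}\label{step}
c_i\,w(W_{i-1})\leqslant c_i\,w(f)\leqslant
c_i\bigl(w(f_u)+\langle u,v_i\rangle\bigr)+\tfrac12(A_{i-1}-A_i).
\end{equation}
Choose $f$ and $u$ with $w(f_u)=w(W_i)$. Since $f_{-u}=f_u$, we may assume that $\langle u,v_i\rangle\leqslant 0$. Then \eqref{step} yields
\begin{equation}\label{half}
\psi_i(w)\leqslant\tfrac12(A_{i-1}-A_i).
\end{equation}
Summing over $i$, we get $\Psi(w)\leqslant\frac12A_T(w)$. If $e>1$, this and Proposition~\ref{propinertia} give \eqref{main}.

Now let $e=1$. Let $i$ be the index for which $w_{i-1}$ is non-trivial and $w_i$ is trivial. Then $A_i=0$, and $\psi_l(w)=0$ for $l>i$. For $l<i$ we have $\psi_l(w)\leqslant A_{l-1}-A_l$ by \eqref{half}. It remains to check that
$$
\psi_i(w)\leqslant A_{i-1}-1 .
$$

Suppose first that $v_i\neq 0$. By the definition of $\tau_i$, some exponent $u\in M_i$ occurring in $W_{i-1}$ has $\langle u,v_i\rangle\leqslant-\tau_i$. Since $w_i$ is trivial, \eqref{step} gives
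$$
\psi_i(w)\leqslant -1+\tfrac12A_{i-1}\leqslant A_{i-1}-1.
$$

Suppose next that $v_i=0$. Then $w_{i-1}$ is non-trivial and vanishes on all characters of $S_{i-1}$, so $A_{i-1}\geqslant 1$. If $A_{i-1}\geqslant2$, the required bound follows from \eqref{half}. If $A_{i-1}=1$, then $w_{i-1}$ is the order of vanishing along a prime divisor of $S_{i-1}$. The elements of $W_{i-1}$ have no common factor, so $\psi_i(w)=0$. This proves \eqref{main}.

\medskip
{\bf Step 4. A free rational curve.}
Choose non-singular projective models $Y^+$ and $Z^+$ on which $\pi$ is a morphism. Let $\sigma\colon V\to Y^+$ be the normalization of $Y^+$ in $\C(T)$. It is finite of degree $|\Gamma|$. In the sums below $E$ runs over the prime divisors of $V$, and $e_E$ is the ramification index of $\sigma$ along $E$. The ramification formula, applied to $\dv\omega_T$, gives
$$
\sum_E\bigl(A_T(\ord_E)-e_E\bigr)E\sim\sigma^*K_{Y^+}.
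$$
Define Weil divisors
$$
D_i=-\sum_E\ord_E(W_i)\,E .
$$
Then $D_m=0$. Each $D_i$ is linearly equivalent to an effective divisor, because $D_i+\dv f\geqslant0$ for $f\in W_i$. Moreover,
$$
-\sum_E\Psi(\ord_E)\,E=c_1D_0-\sum_{i=1}^{m-1}(c_i-c_{i+1})D_i .
$$
The numbers $c_i-c_{i+1}$ are non-negative. So \eqref{main} shows that $\sigma^*K_{Y^+}+c_1D_0$ is $\Q$-linearly equivalent to an effective $\Q$-divisor.

Let $D$ be the smallest effective divisor on $Y^+$ that bounds the poles of all the functions $z_l^{|\Gamma|}$. Then $D_0+\dv f^{(0)}=\sigma^*D$. Pushing forward by $\sigma$, we conclude that
\begin{equation}\label{effective}
K_{Y^+}+c_1D\sim_{\Q}\Delta\geqslant 0
\end{equation}
for some $\Q$-divisor $\Delta$.

The functions $z_l$ come from $Z^+$, so a general fibre $\Phi$ of $\pi$ is disjoint from $D$. This fibre is non-singular, rationally connected and of positive dimension. It therefore carries a free rational curve $C$. The normal bundle of $\Phi$ is trivial, so $C$ is free in $Y^+$ as well. A free curve satisfies $(K_{Y^+}\cdot C)\leqslant-2$ and has non-negative degree on every effective divisor \cite[Section~II.3]{Kol}. As $(D\cdot C)=0$, this contradicts \eqref{effective}.

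This proves \eqref{claim}, and with it Theorem~\ref{th2}. \qed

\section{Estimates for valuations}\label{sec4}

\begin{proof}[Proof of Proposition~\ref{propnewton}]
Both sides are homogeneous in $w$, so we may assume that $w=\ord_E$. Let $s=\dim S$ and $n=\dim(T\times S)$.

We first express the right-hand side through a single differential form. Choose a non-singular affine model $U'$ of $\C(S)$ and an \'etale map $(t_1,\dots,t_s)\colon U'\to{\mathbb A}^s$ as follows. If $w'$ is trivial, take $U'=S$ with its torus coordinates. If $w'=b\ord_{E'}$, take a neighbourhood of the generic point of $E'$ on which $E'$ is given by $t_1=0$. Put
$$
\eta=\frac{dt_1}{t_1}\wedge\dots\wedge\frac{dt_s}{t_s},\qquad
\Omega=\omega_T\wedge\eta .
$$
In the second case $\eta$ has a simple pole along $E'$. In both cases, therefore, $w'(\omega_S/\eta)=A_S(w')$, and so
$$
A:=1+\ord_E\Omega=A_{T\times S}(w)-A_S(w').
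$$

Next we normalize $f$. Let $\Sigma$ be the set of exponents $u$ for which $w(f_ux^u)$ is minimal. Let $u_0$ be a vertex of the convex hull of $\Sigma$. Dividing $f$ by $f_{u_0}x^{u_0}$, we may assume that $u_0=0$ and $f_0=1$. Now $0\in P$, and $w(f_ux^u)\geqslant0$ for all $u$, with equality exactly for $u\in\Sigma$. We must show that $\lambda w(f)\leqslant A$.

Since $0$ is a vertex of the convex hull of $\Sigma$, we have the following property.
\begin{itemize}
\item[$(*)$] If $u_1,\dots,u_a$ are exponents of $f$ with sum zero, and not all of them are zero, then $w'(f_{u_1}\cdots f_{u_a})>0$.
\end{itemize}
In particular, no such tuples exist when $w'$ is trivial.

Shrink $U'$ so that each non-zero $f_u$ is a unit if $w'$ is trivial, and a unit times a power of $t_1$ otherwise. Then choose a non-singular affine neighbourhood $U$ of the generic point of $E$, with \'etale coordinates $y_1,\dots,y_n$, such that:
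\begin{itemize}
\item $E\cap U$ is given by $y_1=0$;
\item the projection to $S$ induces a morphism $U\to U'$;
\item each of $f$, the $t_l$ and the coordinates $x_l$ of $T$ is a unit on $U$ times a power of $y_1$;
\item $\Omega$ is a unit times $y_1^{A-1}dy_1\wedge\dots\wedge dy_n$.
\end{itemize}
All these data are defined over a finitely generated subring of $\C$. After localizing that ring, the listed properties hold on every geometric closed fibre, with the same exponents of $t_1$ and $y_1$. We may also assume that the fibres of $U$, $U'$ and $E\cap U$ are irreducible. Such fibres exist in arbitrarily large characteristic $p$. We pass to one of them and keep the notation.

Let $\cC$ be the Cartier operator on rational $n$-forms \cite[Section~1.3]{BK}. It is additive and satisfies $\cC(\theta^p\xi)=\theta\,\cC(\xi)$. If $z_1,\dots,z_n$ are rational functions with $\omega_z=\bigwedge_l dz_l/z_l\neq0$, then for $\alpha\in\Z^n$
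\begin{equation}\label{cartier}
\cC(z^\alpha\omega_z)=
\begin{cases}
z^{\alpha/p}\omega_z&\text{if }\alpha\in p\Z^n,\\
0&\text{otherwise.}
\end{cases}
\end{equation}
Every regular function on $U$ has the form $\sum\theta_\alpha^py^\alpha$, with $0\leqslant\alpha_l<p$ and $\theta_\alpha$ regular. The same holds on $U'$ with $t$ in place of $y$. So \eqref{cartier}, applied to $z=y$, shows that every non-zero rational $n$-form $\xi$ satisfies
\begin{equation}\label{order}
1+\ord_E\cC(\xi)\geqslant\frac1p\,(1+\ord_E\xi).
\end{equation}

Put $a=\lfloor\lambda p\rfloor$ and expand
$$
f^a=\sum_{u\in aP\cap M}h_ux^u,
$$
where the $h_u$ are rational functions on $U'$. No non-zero exponent $u$ in this sum lies in $pM$. Otherwise $u/p$ would be a non-zero lattice point of $\lambda P\subset\lambda(P-P)$. Applying \eqref{cartier} to $z=(x,t)$, we obtain
$$
\cC(f^a\Omega)=\cC(h_0\Omega).
$$
If $w'$ is trivial, then $h_0=1$ by $(*)$, and $\cC(h_0\Omega)=\Omega$. Otherwise $(*)$ gives $h_0=1+t_1\theta$ with $\theta$ regular on $U'$. Writing $\theta=\sum\theta_\alpha^pt^\alpha$, we get
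$$
\cC(h_0\Omega)=(1+t_1\theta_{(p-1,0,\dots,0)})\,\Omega,
$$
and $t_1$ vanishes on $E$. In both cases $1+\ord_E\cC(f^a\Omega)=A$. Now \eqref{order} reads
$$
A\geqslant\frac1p\bigl(\lfloor\lambda p\rfloor\,w(f)+A\bigr).
$$
Letting $p$ tend to infinity, we get $A\geqslant\lambda w(f)$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{propinertia}]
Let $n=\rk M$, and let $\cO_w$ be the valuation ring. The inertia group of $w$ is cyclic of order $e$. Let $\gamma$ be a generator. It acts trivially on the residue field, and there is a uniformizer $y_1$ with $\gamma y_1=\varepsilon y_1$, where $\varepsilon$ is a primitive $e$-th root of unity. By averaging, choose $\gamma$-invariant elements $y_2,\dots,y_n\in\cO_w$ that lift a transcendence basis of the residue field. The forms
\begin{equation}\label{logbasis}
dy_1/y_1,\ dy_2,\ \dots,\ dy_n
\end{equation}
are $\gamma$-invariant. Their $\cO_w$-span contains $df/f$ for every non-zero rational function $f$.

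The space of translation invariant $1$-forms on $T$ is $M\otimes\C$. Choose a basis $\eta_1,\dots,\eta_n$ of it with
$$
\gamma\eta_l=\varepsilon^{k_l}\eta_l,\qquad 0\leqslant k_l<e.
$$
The coefficients of $\eta_l$ in the basis \eqref{logbasis} lie in $\cO_w$, and $\gamma$ multiplies them by $\varepsilon^{k_l}$. So the order of each non-zero coefficient is congruent to $k_l$ modulo $e$, and hence is at least $k_l$. Taking the exterior product, we get
$$
A_T(w)\geqslant k_1+\dots+k_n .
$$
Since $\gamma$ is an integer matrix, the eigenvalues $\varepsilon^k$ and $\varepsilon^{e-k}$ have equal multiplicities. The right-hand side therefore equals $\frac e2\rk(\gamma-1)$, which is at least $2e$.
\end{proof}

\section{Construction of the lattices}\label{sec5}

We prove Proposition~\ref{proplattice} by counting ideal classes. We keep the notation of Section~\ref{sec2}.

The centre of $B$ is the totally real field $F=\Q(\zeta+\zeta^{-1})$, with ring of integers $R=\Z[\zeta+\zeta^{-1}]$. It has degree $r$ and discriminant $d_F=\frac12(2r)^r$. The algebra $B$ is the quaternion algebra $(-1,-1)_F$. It is ramified at all $r$ real places and at no odd prime. There is only one prime above $2$, and $r$ is even, so $B$ is split at all finite primes.

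Fix a maximal order $\cO\supset\Lambda$. For every finite prime $\mathfrak p$ we have $\cO_{\mathfrak p}\cong{\rm Mat}_2(R_{\mathfrak p})$. A hat will denote the tensor product with $\widehat\Z$. We use four classical results.
\begin{itemize}
\item \emph{Weber's theorem} \cite{Weber}: the narrow class number of $F$ is odd. In particular, it equals the class number $h$.
\item \emph{Eichler's mass formula} \cite[Main Theorem~26.1.5]{Voight}:
$$
\sum_{[I]}\frac{1}{[\cO_I^\times:R^\times]}=\frac{2\,\zeta_F(2)\,d_F^{3/2}\,h}{(2\pi)^{2r}} .
$$
Here $[I]$ runs over the classes of non-zero fractional left $\cO$-ideals, $\cO_I$ is the right order of $I$, and $\zeta_F$ is the Dedekind zeta function.
\item \emph{The Hasse--Schilling theorem} \cite[Main Theorem~14.7.4]{Voight}: every totally positive element of $F$ is a reduced norm from $B$.
\item \emph{Strong approximation} \cite[Theorem~7.12]{PR}: $SL_2(B)$ is dense in $SL_2(\widehat B)$. Here $SL_2$ denotes the matrices of reduced norm one. They form a simply connected, absolutely almost simple, isotropic group over $F$.
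\end{itemize}

\medskip
{\bf Step 1. Many stably free modules.}
Send an ideal class $[I]$ to the narrow class of $\nrd I$. Multiplication by a fractional ideal $\mathfrak a$ of $R$ permutes the classes $[I]$ and multiplies $\nrd I$ by $\mathfrak a^2$. By Weber's theorem, all $h$ fibres of this map have the same size. Let $\mathcal S$ be the fibre over the trivial class. We have $\zeta_F(2)>1$ and $2^{3/2}/(2\pi)^2>1/14$. So the mass formula gives
\begin{equation}\label{lower}
|\mathcal S|\geqslant\frac{2\,d_F^{3/2}}{(2\pi)^{2r}}
\geqslant\frac1{\sqrt2}\Bigl(\frac{r^{3/2}}{14}\Bigr)^{r}.
\end{equation}

By the Hasse--Schilling theorem, each class in $\mathcal S$ contains an ideal $I$ with $\nrd I=R$. Write $\widehat I=\widehat\cO\alpha$ with $\alpha\in\widehat B^\times$. The reduced norm maps $\widehat\cO^\times$ onto $\widehat R^\times$, so we may assume that $\nrd\alpha=1$. Put
$$
M=B\cap\widehat\Lambda\alpha .
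$$
This is a lattice of rank $d$ and a left $\Lambda$-module. It satisfies $\widehat M=\widehat\Lambda\alpha$ and $\cO M=I$.

By strong approximation, ${\rm diag}(\alpha,1)=\kappa\delta$ with $\kappa\in GL_2(\widehat\Lambda)$ and $\delta\in SL_2(B)$. Letting matrices act on row vectors, we get $\widehat M\oplus\widehat\Lambda=\widehat\Lambda^2\delta$. Hence
$$
M\oplus\Lambda=\Lambda^2\delta\cong\Lambda^2 .
$$
Condition (W1) holds for $(M,G)$ because $B$ is a division algebra. Fix one such $M$ for each class in $\mathcal S$. It remains to show that at least one of them satisfies (W2).

\medskip
{\bf Step 2. Failure of (W2) gives a small element.}
Suppose that (W2) fails for $M$. As $-1\in G$, there are non-zero $u\in M$ and $v\in N$ with $|\langle gu,v\rangle|\leqslant4$ for all $g\in G$. Define $\rho\colon M\to\Lambda$ by
$$
\rho(y)=\frac12\sum_{g\in G}\langle g^{-1}y,v\rangle\,g
=\sum_{l=1}^d\langle g_l^{-1}y,v\rangle\,g_l .
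$$
This map is non-zero and $G$-equivariant. It extends to an endomorphism of the left $B$-module $B$, so it is right multiplication by some $\beta\in B^\times$. The element $b=u\beta$ is non-zero and has the form
\begin{equation}\label{small}
b=\sum_{l=1}^d b_lg_l,\qquad b_l\in\Z,\quad |b_l|\leqslant4 .
\end{equation}
The ideal $I\beta=\cO M\beta$ lies in the class of $I$, and
$$
b\in I\beta\subset\cO .
$$

\medskip
{\bf Step 3. Few ideals contain a small element.}
There are fewer than $9^{4r}$ non-zero elements of the form \eqref{small}. Fix one of them. We have ${\rm Tr}_{F/\Q}\nrd b=r\sum b_l^2$, and $\nrd b$ is totally positive. The inequality of arithmetic and geometric means gives
$$
{\rm N}_{F/\Q}\nrd b\leqslant\Bigl(\sum_l b_l^2\Bigr)^r\leqslant(64r)^r .
$$

We count the left ideals of $\cO$ containing $b$ one prime at a time. Let $\mathfrak p$ have norm $q$. Taking row spans identifies the left ideals of $\cO_{\mathfrak p}$ containing $b$ with the submodules of
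$$
R_{\mathfrak p}^2/R_{\mathfrak p}^2b\cong R/\mathfrak p^{a}\oplus R/\mathfrak p^{a'},
\qquad a\leqslant a',\quad a+a'=\ord_{\mathfrak p}\nrd b .
$$
A submodule is determined by its projection $L_1$ to the first summand, its intersection $L_2$ with the second, and a homomorphism $L_1\to(R/\mathfrak p^{a'})/L_2$. So there are at most $(a'+1)^2q^a$ submodules. This number is at most $q^{a+a'}$ if $q\geqslant4$, and at most $3q^{a+a'}$ if $q=2$.

There is exactly one prime of norm $2$. There is none of norm $3$, because $3\not\equiv\pm1\pmod{4r}$. Thus at most $3\,{\rm N}_{F/\Q}\nrd b$ left ideals of $\cO$ contain $b$.

By Step 2, the number of classes in $\mathcal S$ for which (W2) fails is at most
$$
3\cdot9^{4r}(64r)^r<3\,(2^{19}r)^r .
$$
On the other hand, $\sqrt r\geqslant2^{23}$, so \eqref{lower} gives
$$
|\mathcal S|\geqslant\frac1{\sqrt2}\Bigl(\frac87\Bigr)^r(2^{19}r)^r>3\,(2^{19}r)^r .
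$$
Hence some class in $\mathcal S$ yields a wide lattice. This proves Proposition~\ref{proplattice}. \qed

\section{Further consequences}

Corollary~\ref{cor1} determines the birational automorphisms of a power. Theorem~\ref{th2}, with $\Pi=S_m$, shows that symmetric powers are not fibred at all.

\begin{corollary}
Let $X$ be a wide quotient and $m\geqslant1$. Then
$$
\Bir(X^m)=\Bir(X)^m\rtimes S_m ,
$$
and every rationally connected fibration of $\Sym^mX$ is birational or constant.
\end{corollary}

The varieties $\Sym^mX_d$ are nevertheless stably rational. By the no-name lemma, $\Sym^mX_d\times\PP^{md}$ is birational to $\Sym^m(X_d\times{\mathbb A}^d)$, and symmetric powers of rational varieties are rational \cite{Mat}.

Let ${\rm Burn}(\C)$ be the Burnside ring of \cite{KT}. It is the free abelian group on birational types of varieties, with multiplication given by the direct product. Put ${\mathbb L}=[\PP^1]$. The next claim shows, in particular, that the ${\mathbb L}$-power torsion in this ring is not a nil ideal.

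\begin{corollary}
The elements $\xi_d=[X_d]-{\mathbb L}^d$ of ${\rm Burn}(\C)$ satisfy ${\mathbb L}^d\xi_d=0$ and are algebraically independent over $\Z$.
\end{corollary}

\begin{proof}
The first claim is Theorem~\ref{th1}(i). The quotient ${\rm Burn}(\C)/({\mathbb L})$ is the free abelian group on the non-ruled birational types. By Corollary~\ref{cor2}, distinct monomials in the $\xi_d$ map to distinct elements of this basis.
\end{proof}

\begin{remark}
We have not tried to optimize the bound $d\geqslant2^{48}$, which comes from the rough count in Section~\ref{sec5}. We do not know whether some stably rational threefold has no rational power.
\end{remark}

\section{Historical remarks}

The first stably rational irrational varieties were found by Beauville, Colliot-Th\'el\`ene, Sansuc and Swinnerton-Dyer \cite{BCSS}; see also \cite{SB}. Tschinkel and Zhang \cite{TZ} constructed stably rational smooth cubic hypersurfaces. The irrational varieties with rational powers in \cite{GX} are derived from their cubic threefolds.

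Theorem~\ref{th2} is an analogue of Pukhlikov's theorem on Fano direct products \cite{P05}. That theorem gives the same description of rationally connected fibrations for products of Fano varieties satisfying suitable canonicity conditions, such as general hypersurfaces of index one and large dimension. The device of treating first the factor on which the linear system has the smallest degree is taken from that paper. The method of Step~4 in Section~\ref{sec3}, which compares the ramification formula for a Galois cover with discrepancy bounds along free rational curves, is used in \cite{P20} to exclude rationally connected abelian covers. Toric varieties with an irreducible action of a finite group on the lattice were studied by Cheltsov, Dubouloz and Kishimoto \cite{CDK}, who proved equivariant solidity for sufficiently large groups.

Proposition~\ref{propnewton} is a relative toric counterpart of the bound of Ein and Lazarsfeld for singularities of pluri-theta divisors \cite{EL}. Its proof follows the argument by which Frobenius splitting implies log canonicity, due to Hara and Watanabe \cite{HW}. Proposition~\ref{propinertia} is a logarithmic form of the Reid--Tai estimate \cite{Reid}. Stably free non-free modules for generalized quaternion groups were discovered by Swan \cite{Swan}. The use of the mass formula to count stably free ideal classes goes back to Vign\'eras \cite{Vig}.

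\end{document}
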